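# Almost sure global well-posedness below the scaling regularity for the 3D periodic cubic nonlinear Schrödinger equation, via entropy bounds on transported Gaussian measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing cubic Schrödinger equation on $\mathbb T^3$ with data distributed according to the Gaussian measure $\mu_s$ of covariance $(1-\Delta)^{-s}$. These data have infinite energy when $s\le\frac52$, and they lie outside the scaling-critical space $H^{1/2}$ when $s\le2$. We prove that for every $\frac{11}6<s\le\frac52$ they almost surely generate unique global solutions, with polynomial bounds in time. At each time, the solution is the sum of a field of law exactly $\mu_s$ and a function of finite energy. The proof uses neither an invariant measure nor quasi-invariance. It writes the renormalized kinetic energy as a sum of relative entropies and mutual informations of noisy observations of the solution, and shows that the informations are almost conserved.

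## 1. Introduction

This paper concerns the equation
$$
i\partial_tu+\Delta u=|u|^2u,\qquad u|_{t=0}=u_0,\qquad (t,x)\in\mathbb R\times\mathbb T^3, \tag{NLS}
$$
where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with the random data
$$
u_0=\sum_{n\in\mathbb Z^3}\frac{g_n}{\langle n\rangle^{s}}e^{in\cdot x}.
$$
The $g_n$ are independent standard complex Gaussians, and $\mu_s$ denotes the law of $u_0$. Almost surely, $u_0\in H^r$ if and only if $r<s-\frac32$.

**Local well-posedness.** Bourgain [1] proved that (NLS) is locally well-posed in $H^r$ for $r>\frac12$. The exponent $\frac12$ is critical for the scaling, and below it one meets norm inflation [6]. Random data do better. Almost sure local well-posedness was proved by Yue [21] for $s>\frac{13}7$, and by Deng, Nahmod and Yue [9] for $s>1$ after Wick ordering.

**Deterministic globalization arguments.** For $r\ge1$, solutions are global by conservation of the mass and of
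$$
\|u\|_{H^1}^2+\tfrac12\|u\|_{L^4}^4. \tag{1.1}
$$
Below $H^1$ one uses almost conservation laws [7]. On $\mathbb R^3$, Su and Zhao [18] recently reached every $r>\frac12$ in this way. On $\mathbb T^3$, Song and Zhang [17] proved global existence in $H^{1/2}$ under the assumption that this norm stays bounded. Such arguments do not apply for $r<\frac12$.

**Probabilistic globalization argument.** Let $\Pi=\Pi_M$ be the projector onto the frequencies $|n|_\infty\le M$. The truncated equation
$$
i\partial_tu+\Delta u=F(u):=\Pi(|u|^2u),\qquad u|_{t=0}=\Pi u_0, \tag{1.2}
$$
conserves the mass and (1.1), so its solutions are global. Our main result is the following.

**Theorem 1.1.** *Let $\frac{11}6<s\le\frac52$. For $\mu_s$-almost every $u_0$, equation (NLS) has a unique global solution*
$$
u\in C(\mathbb R;L^2(\mathbb T^3))\cap L^2_{\rm loc}(\mathbb R;L^\infty(\mathbb T^3)).
$$
*For every $r<s-\frac32$ it belongs to $C(\mathbb R;H^r)$, and the solutions of (1.2) converge to it in probability in $C([-T,T];H^r)$ for all $T$.*

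The theorem covers every Sobolev regularity between $\frac13$ and $1$, with no smallness or symmetry assumption. We know of no earlier global result for $\mu_s$-typical data with $\frac32<s\le2$.

Three kinds of arguments have been used to globalize random solutions.

- Bourgain's argument [2, 3] needs an invariant measure.
- One can subtract the linear evolution and control the smoother remainder. This was done by Burq and Tzvetkov [5] for the cubic wave equation on $\mathbb T^3$, by Colliander and Oh [8] for the cubic NLS on $\mathbb T$, and by Shen, Soffer and Wu [16] for randomized radial data on $\mathbb R^3$. For (NLS) the remainder is only expected to gain half a derivative, which does not put it in $H^1$ when $s\le2$.
- One can use the quasi-invariance of $\mu_s$, a program begun by Tzvetkov [20]. This was done by Forlano and Tolomeo [11] and by Knezevitch [14].

The last of these papers is our starting point. It treats odd powers $p\ge5$ on $\mathbb T$, about $1/p$ derivatives below the energy space and within the deterministic local theory. It combines a renormalized energy and a normal form with bounds on Radon–Nikodym derivatives.

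We also compare the law of $u(t)$ with $\mu_s$, but only after adding to both a Gaussian noise $\xi_N$ that hides the frequencies above $N$. Let $H_N\ge0$ be the relative entropy of the two smoothed laws. Let $I_N$ be the mutual information between $u(t)$ and $u(t)+\xi_N$. For a suitable noise and a constant $k_s>0$, conservation of (1.1) says exactly that
$$
\int_0^\infty (H_N+I_N)\,N^{1-2s}\,dN+\frac{k_s}2\,\mathbb E\|u(t)\|_{L^4}^4
$$
is constant along (1.2). The divergent part of the kinetic energy is carried by $I_N$. The term $H_N$ controls the transport distance to $\mu_s$ in the $H^1$ norm. It therefore suffices to show that $I_N$ varies slowly.

The derivative of $I_N$ is the mean growth rate of the squared distance between two solutions that explain the same observation. Their difference is a difference of two noises. It thus obeys Gaussian $L^\infty$ bounds, however concentrated the solutions themselves are. This replaces the subcritical local theory.

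**Properties of the resulting flow.** Write $\Phi_tu_0=u(t)$.

**Theorem 1.2.** *Let $\frac{11}6<s\le\frac52$. There are $C,\beta>0$ such that for every $t$ one can construct random variables $u_0$ and $z$, both of law $\mu_s$, with*
$$
\mathbb E\|\Phi_tu_0-z\|_{H^1}^2\le C(1+|t|)^\beta .
$$

**Corollary 1.3.** *Let $\frac{11}6<s\le\frac52$ and $r<s-\frac32$. There is $\beta>0$ such that, for $\mu_s$-almost every $u_0$,*
$$
\|\Phi_tu_0\|_{H^r}+\|\Phi_tu_0\|_{L^4}\le C(u_0)(1+|t|)^\beta\qquad\text{for all }t\in\mathbb R.
$$

**Further remarks and comments.**

- The threshold $\frac{11}6$ comes from the estimates of Sections 6 and 7. We do not expect it to be optimal, and we do not treat $\frac32<s\le\frac{11}6$.
- We make no claim about quasi-invariance. Heuristically it should fail for $s\le2$: resonant interactions of the zero mode with three modes of size $N$ contribute a variance of order $N^{4-2s}$ to $\frac d{dt}\|u\|_{H^s}^2$.
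- Lemma 2.5 is a form of the de Bruijn and I-MMSE identities [12]. The coupling in Lemma 5.2 is a discrete version of Föllmer's construction (see [15]), related to stochastic localization [10]. Lemma 3.2 sums short-time Strichartz estimates as in [4].

## 2. Preliminaries

Fix $\frac{11}6<s\le\frac52$ and set
$$
\alpha=s-\tfrac32,\qquad \delta=\min(\alpha-\tfrac13,\tfrac1{20}),\qquad \sigma=\tfrac13+\delta\le\alpha .
$$
The parameter $\kappa>0$ is any sufficiently small number, depending on $\delta$. Constants may depend on $s$ and $\kappa$, but never on $M$.

The torus has measure one, $\|\cdot\|_q$ is the $L^q$ norm, $\langle f,g\rangle=\int f\bar g$, and $S(t)=e^{it\Delta}$. We write $\mathcal V$ for the range of $\Pi$ and $\mu=\Pi_\#\mu_s$.

The letters $K,L,J$ denote dyadic integers. The multiplier $P_{\le K}$ has symbol $\varphi(|n|/K)$, where $0\le\varphi\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. We put $P_{\le1/2}=0$, $P_K=P_{\le K}-P_{\le K/2}$ and $f_K=P_Kf$. On every $L^q$, $1\le q\le\infty$, one has the standard bounds
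$$
\|S(t)P_{\le K}\|\lesssim\langle tK^2\rangle^2,\qquad \|\Pi P_{\le K}\|\lesssim\log^3(2K). \tag{2.1}
$$

### 2.1. The a priori sets

Define
$$
\|f\|_{(K)}=\inf\Big\{K^{\alpha-\kappa}\sup_t\|S(t)a\|_\infty+K\|b\|_2:\ f_K=a+b\Big\}.
$$
Up to a constant, $a$ and $b$ may be taken with frequencies $|n|\le4K$. For $E\ge1$ let
$$
\mathcal B_E=\big\{f:\ \|f\|_2\le E^\kappa,\quad \|f\|_4^4\le E,\quad \|f\|_{(K)}\le E^{1/2}K^\kappa\ \text{ for all }K\big\}.
$$

**Lemma 2.1.** *Let $f\in\mathcal B_E$ and $3/q_*=\frac12+3\kappa$. Then:*

1. *$\|f\|_{H^{\alpha-3\kappa}}+\|f\|_{q_*}\lesssim E^{1/2}$ and $\|P_{\le K}(|f|^2f)\|_2\lesssim E^{3/2}K^{9\kappa}$.*
2. *$\|S(t)P_{>L}f\|_4\lesssim E^{1/2}L^{-1/5}$ for all $t$.*
3. *$\|S(\tau t)P_{\le K}f\|_4\lesssim\langle t\rangle^2E^{1/4}$ whenever $0\le\tau\le\max(K^{-2},E^{-3})$.*

*Proof.* For $q\ge2$, Bernstein's inequality gives
$$
\|S(t)f_K\|_q\lesssim E^{1/2}K^{2\kappa}(K^{-\alpha}+K^{1/2-3/q}).
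$$
Summing gives (2) and the first part of (1). The second part is Bernstein's inequality from $L^{q_*/3}$ to $L^2$. If $\tau\le K^{-2}$, (3) follows from (2.1). If $\tau\le E^{-3}$, split at a frequency $L\sim E^{3/2}$ and use (2.1) below $L$ and (2) above. ∎

### 2.2. The resonant function

For $n_1-n_2+n_3-n_4=0$ let $\Omega=|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2$. Restrict each $n_j$ to the support of a dyadic multiplier. Order the four positions by decreasing dyadic size $K=K_1\ge K_2\ge K_3\ge K_4$, breaking ties in a fixed way. The words *first*, ..., *last* refer to this order, and *parity* refers to the index $j$. Note that $K_2\gtrsim K$.

**Lemma 2.2.**

1. *If both positions of parity opposite to the first have dyadic size at most $K/16$, then $|\Omega|\ge K^2/8$.*
2. *Let $0<\tau\le1/K$ and fix the last frequency. The number of quadruples with $|\Omega|<1/(8\tau)$ is $\lesssim K^2K_3^2/\tau$. If $\tau\le K^{-2}$, this holds with no condition on $\Omega$.*

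*Proof.* In (1) we have $|\Omega|\ge K^2/4-2(K/8)^2$.

In (2) the total number of quadruples is $\lesssim K^3K_3^3$, which settles the case $\tau\le K^{-2}$. Let $\tau>K^{-2}$. By (1), either there is no quadruple, or some position of parity opposite to the last has size $\lesssim K_3$. Subtract the last frequency from the two frequencies of opposite parity. This gives vectors with $|a|\lesssim K_3$, $|b|\lesssim K$ and $|\Omega|=2|a\cdot b|$. For $a\ne0$ there are $\lesssim K^2(1+1/(\tau|a|))$ choices of $b$, and for $a=0$ there are $\lesssim K^3$. Sum over $a$. ∎

### 2.3. Probabilistic tools

A *Gaussian field with spectrum $\Gamma$* is a random variable distributed as $\sum_{|n|_\infty\le M}\Gamma(n)^{1/2}g_ne^{in\cdot x}$. The measure $\mu$ has spectrum $\lambda(n)=\langle n\rangle^{-2s}$.

**Lemma 2.3.** *If a Gaussian field $\xi$ has spectrum at most $a^2$ on the support of $P_K$, then for $p\ge2$*
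$$
\Big(\mathbb E\sup_t\|S(t)P_K\xi\|_\infty^p\Big)^{1/p}\lesssim\sqrt p\;aK^{3/2+\kappa}.
$$

This follows from the Gaussian moment bound at each $(t,x)$ and Bernstein's inequality on $\mathbb T^{1+3}$.

We also use the random tensor estimate of Deng, Nahmod and Yue.

**Lemma 2.4** ([9, Propositions 2.8 and 4.14], [13, Theorem 1.3]). *Let $h_{abk_1\dots k_m}$ be a deterministic tensor whose indices are lattice points of size $\lesssim K$. Let each $g^{\iota_j}$ stand for $g$ or $\bar g$. Assume that $h$ vanishes on pairings, that is, whenever $k_i=k_j$ and $\iota_i\neq\iota_j$. Then*
$$
\Big(\mathbb E\Big\|\sum_kh_{abk}\prod_jg_{k_j}^{\iota_j}\Big\|_{\ell^2_a\to\ell^2_b}^p\Big)^{1/p}\lesssim_{p,m}\log^{m/2}(2K)\,\max_{X\subset\{1,\dots,m\}}\|h\|_{\ell^2_{ak_X}\to\ell^2_{bk_{X^c}}}.
$$

Two independent Gaussian families are covered by adding a coordinate to the index $k$.

We write $\mathsf h$ for differential entropy and $\operatorname{Ent}(X|X')$ for the relative entropy of the laws of $X$ and $X'$. We use freely the chain rule, convexity, and the data processing inequality. Let $\xi$ be a Gaussian field with spectrum $\Gamma$.

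- For deterministic $f$, one has $\operatorname{Ent}(\xi+f|\xi)=\sum|\hat f(n)|^2/\Gamma(n)$.
- By Talagrand's inequality [19], any $X$ can be coupled with $\xi$ so that
$$
\mathbb E\sum_n|\hat X(n)-\hat\xi(n)|^2/\Gamma(n)\le\operatorname{Ent}(X|\xi). \tag{2.2}
$$

A *replica* of $u$ given $Y$ is a variable $u'$ such that $u$ and $u'$ are independent and identically distributed conditionally on $Y$. For any map $G$ we write
$$
[G]=G(u)-G(u').
$$

**Lemma 2.5.** *Let $u$ be a bounded random element of $\mathcal V$. Let $G_\theta(u)\in\mathbb C^k$ be $C^1$ in $(\theta,u)$, and let $\xi$ be an independent standard complex Gaussian vector. Let $u'$ be a replica given $Y_\theta=G_\theta(u)+\xi$. Then $[G_\theta]=\xi'-\xi$, where $\xi'$ has the law of $\xi$, and*
$$
\frac d{d\theta}\mathsf h(Y_\theta)=\mathbb E\operatorname{Re}\big\langle[\partial_\theta G_\theta],[G_\theta]\big\rangle .
$$

*Proof.* Take $\xi'=Y_\theta-G_\theta(u')$. It has the law of $\xi$ because $(u',Y_\theta)$ has the law of $(u,Y_\theta)$.

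The density $p$ of $Y_\theta$ is a compactly supported mixture of Gaussians, so we may differentiate under the integral. It satisfies
$$
\partial_\theta p=-\operatorname{div}\big(p\,\mathbb E[\partial_\theta G_\theta|Y_\theta=y]\big),\qquad \nabla\log p=-2\big(y-\mathbb E[G_\theta|Y_\theta=y]\big).
$$
Integrating by parts gives
$$
\frac d{d\theta}\mathsf h(Y_\theta)=2\,\mathbb E\operatorname{Re}\langle\partial_\theta G_\theta(u),\xi+[G_\theta]\rangle.
$$
The term with $\xi$ vanishes by independence. Symmetrize the other term in $u$ and $u'$. ∎

## 3. Conditional energy bound and globalization

In this section we deduce Theorem 1.1 from the following proposition, which is proved in Sections 5–7.

**Proposition 3.1.** *There are $c\in(0,1)$ and $E_0$ with the following property. Let $E\ge E_0$ and $0\le T\le E^c$. Let $A\subset\mathcal V$ be a Borel set with $\mu(A)\ge e^{-E^c}$. Assume that the solutions of (1.2) starting in $A$ stay in $\mathcal B_E$ on $[0,T]$. If $u(0)$ has law $\mu(\cdot|A)$, then $u$ can be coupled with a variable $z$ of law $\mu$ so that*
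$$
\mathbb E\|u(T)-z\|_{H^1}^2+\mathbb E\|u(T)\|_4^4\le E^{1-c}.
$$

### 3.1. A dispersive bound and approximation

**Lemma 3.2.** *If a solution of (1.2) stays in $\mathcal B_E$ on $[-T,T]$, with $1\le T\le E$, then $X:=\|u\|_{L^2([-T,T];L^\infty)}\lesssim E^{31}$.*

*Proof.* Van der Corput's second derivative test gives, for $|t|\le1$,
$$
\Big|\sum_{|k|\le4K}e^{i(kx-k^2t)}\Big|\lesssim\min(K,|t|^{-1/2})+K|t|^{1/2}.
$$
The cube of the right side has integral $\lesssim K$ over $|t|\le K^{-4/5}$. By $TT^*$,
$$
\|S(t)f\|_{L^2_IL^\infty}\lesssim K^{1/2}\|f\|_2
$$
if $|I|\le K^{-4/5}$ and $f$ has frequencies $|n|\le4K$.

Cut $[-T,T]$ into $O(TK^{4/5})$ such intervals and set $a_I=\|P_KF(u)\|_{L^1_IL^2}$. Duhamel's formula and the definition of $\mathcal B_E$ give
$$
\|u_K\|_{L^2_IL^\infty}\lesssim|I|^{1/2}E^{1/2}K^{-1/3}+E^{1/2}K^{\kappa-1/2}+K^{1/2}a_I .
$$
Lemma 2.1 gives $a_I\lesssim E^{3/2}K^{9\kappa-4/5}$. The product estimate
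$$
\||u|^2u\|_{H^{1/3}}\lesssim\|u\|_\infty^2\|u\|_{H^{1/3}} \tag{3.1}
$$
gives $\sum_Ia_I\lesssim K^{-1/3}E^{1/2}X^2$. Hence $K\sum_I a_I^2\lesssim K^{-1/10}E^2X^2$, and
$$
\|u_K\|_{L^2L^\infty}\lesssim EK^{-1/20}(T^{1/2}+X).
$$
Sum this over $K\ge CE^{20}$ and absorb $X$. Bound the lower frequencies by Bernstein's inequality and the mass. ∎

Let $u$ solve (1.2) with parameter $M$. Let $v$ solve (1.2) with a larger parameter, or (NLS), with the same $u_0$. Suppose both have norm at most $B$ in $L^\infty H^{1/3}\cap L^2L^\infty$ on $[-T,T]$. Then (3.1) and Grönwall's lemma give
$$
\|u-v\|_{L^\infty L^2}\le C(B)M^{-1/3}. \tag{3.2}
$$
Grönwall's lemma in $L^2$ also gives uniqueness for (NLS) in $CL^2\cap L^2_{\rm loc}L^\infty$.

### 3.2. The globalization argument

**Lemma 3.3** (Flow tail estimate). *There is $c'>0$ such that, for large $E$ and all $M$,*
$$
\mu\big(u(t)\notin\mathcal B_E\text{ for some }|t|\le E^c\big)\le e^{-E^{c'}}.
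$$

*Proof.* By complex conjugation it suffices to treat $t\ge0$. By Lemma 2.3, $u(0)\in\mathcal B_E$ outside a set of measure at most $e^{-E^\kappa}$, which we discard. Let $t_*$ be the exit time from the closed set $\mathcal B_E$.

Fix $t\le E^c$ and $K$, and put $E'=EK^{2\kappa}$. The event
$$
A=\big\{t\le t_*,\quad \|u(t)\|_4^4+\|u(t)\|_{(K)}^2\ge E'/16\big\}
$$
has measure less than $e^{-E'^c}$. Otherwise Proposition 3.1 would apply with $E'$. Since $\|u\|_{(K)}\lesssim\|z\|_{(K)}+\|u-z\|_{H^1}$ and $\mathbb E\|z\|_{(K)}^2\lesssim1$, it would give $E'\lesssim E'^{1-c}$, which is false for large $E$.

Discard these events for all $K$ and all $t\in(EK)^{-12}\mathbb Z\cap[0,E^c]$. Their total measure is at most $e^{-E^{c/2}}$. At the grid points in $[0,t_*]$ we now have $\|u\|_{(K)}\le\frac14E^{1/2}K^\kappa$. Taking $K=1$, we also have $\|u\|_4\le\frac12E^{1/4}$.

On $[0,t_*]$ the equation gives $\|\partial_tP_{\le K}u\|_2\lesssim K^2E$. So $\|u\|_{(K)}$ varies by $O(1)$ between grid points. The same holds for $\|u\|_4$, by Lemma 2.1(2) with $L\sim E^3$ and Bernstein's inequality.

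If $t_*\le E^c$, all the conditions defining $\mathcal B_E$ other than the one on the mass are therefore strict at $t_*$. Only finitely many are nontrivial on $\mathcal V$, and the mass is conserved. This contradicts the definition of $t_*$. ∎

*Proof of Theorem 1.1.* Let $\mathcal G_{E,M}$ be the set of $u_0$ for which the solution of (1.2) stays in $\mathcal B_E$ for $|t|\le E^c$. Put $\mathcal G_E=\limsup_M\mathcal G_{E,M}$. By Lemma 3.3,
$$
\mu_s(\mathcal G_E)\ge1-e^{-E^{c'}}.
$$
Let $u_0\in\mathcal G_E$. By Lemma 3.2 and (3.2), a subsequence of truncated solutions converges in $C([-E^c,E^c];L^2)$. It is bounded in $L^\infty L^4$, so it converges in $CL^3$ and the limit $u$ solves (NLS). The limit lies in $L^2L^\infty$ and satisfies
$$
\sup_{|t|\le E^c}\big(\|u(t)\|_{H^{\alpha-3\kappa}}+\|u(t)\|_4\big)\lesssim E^{1/2}. \tag{3.3}
$$
By the Borel–Cantelli lemma, almost every $u_0$ lies in $\mathcal G_E$ for all large dyadic $E$. Uniqueness then gives a global solution.

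Applying (3.2) on $\mathcal G_E\cap\mathcal G_{E,M}$ gives convergence in probability in $C([-T,T];L^2)$. Interpolation gives continuity and convergence in $H^r$ for $r<\alpha-3\kappa$, and $\kappa$ is arbitrarily small. ∎

## 4. Transport by the original flow and application

### 4.1. Proof of Theorem 1.2

We may take $t\ge0$. Fix $M$ and put $E_j=2^jC(1+t)^{1/c}$ for $j\ge0$, with $C$ large. Let $A_j$ be the event that $j$ is the least index for which the solution of (1.2) stays in $\mathcal B_{E_j}$ on $[0,t]$. Put $p_j=\mu(A_j)$. Lemma 3.3 gives $\sum p_j=1$ and $p_j\le e^{-E_{j-1}^{c'}}$ for $j\ge1$.

When $p_j>0$, apply Proposition 3.1 to $A_j$ with $E=E_j+\log^{1/c}(1/p_j)$. Mix the resulting couplings with weights $p_j$. Then $u(0)$ and $z$ both have law $\mu$, and
$$
\mathbb E\|u(t)-z\|_{H^1}^2\le\sum_jp_j\big(E_j+\log^{1/c}(1/p_j)\big)\lesssim(1+t)^{1/c}.
$$
By Theorem 1.1, the laws of $(u(0),u(t),z)$ are tight in $(L^2)^3$ as $M\to\infty$. Any limit point is the law of a triple $(u_0,\Phi_tu_0,z)$ with $u_0,z\sim\mu_s$. The bound passes to the limit because the $H^1$ norm is lower semicontinuous on $L^2$. ∎

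### 4.2. Growth of Sobolev norms

For almost every $u_0$, (3.3) holds for all dyadic $E\ge E(u_0)$. Choose $\kappa$ with $r\le\alpha-3\kappa$, and take $E\sim E(u_0)+|t|^{1/c}$. This proves Corollary 1.3. ∎

## 5. Renormalized energy and associated Gaussian couplings

For real $N>0$ define
$$
\psi_N(n)=\big(1+\langle n\rangle^2/N^2\big)^{-3/2},\qquad \Sigma_N(n)=N^{-2s}/\psi_N(n).
$$
The spectrum $\Sigma_N$ decreases in $N$, and $\Sigma_{2N}\le\Sigma_N/8$. Let $(\xi_N)$ be Gaussian fields with spectra $\Sigma_N$, such that for $N<N'$ the increment $\xi_N-\xi_{N'}$ is independent of $(\xi_{N''})_{N''\ge N'}$.

Let $u$ be a bounded random element of $\mathcal V$ and let $z\sim\mu$, both independent of the noise. Set
$$
H_N(u)=\operatorname{Ent}(u+\xi_N\,|\,z+\xi_N),\qquad I_N(u)=\mathsf h(u+\xi_N)-\mathsf h(\xi_N),
$$
$$
\mathcal H(u)=\int_0^\infty H_N(u)N^{1-2s}\,dN,\qquad \mathcal I(u)=\int_0^\infty I_N(u)N^{1-2s}\,dN.
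$$
These quantities are nonnegative and depend only on the law of $u$. By data processing, $H_N$ is nondecreasing in $N$.

**Lemma 5.1.** *There is $k_s>0$ such that, for every solution of (1.2) with bounded random data,*
$$
\mathcal H(u(t))+\mathcal I(u(t))+\tfrac{k_s}2\,\mathbb E\|u(t)\|_4^4
$$
*is finite and independent of $t$. Moreover $\mathcal H(u(t))$ is continuous in $t$.*

*Proof.* Writing out the Gaussian density of $z+\xi_N$ gives
$$
H_N(u)+I_N(u)=\sum_n\log\Big(1+\frac{\lambda(n)}{\Sigma_N(n)}\Big)+\sum_n\frac{\mathbb E|\hat u(n)|^2-\lambda(n)}{\lambda(n)+\Sigma_N(n)}. \tag{5.1}
$$
Each of the finitely many terms is integrable against $N^{1-2s}dN$. The substitution $N=\langle n\rangle x$ gives
$$
\int_0^\infty\frac{N^{1-2s}\,dN}{\lambda(n)+\Sigma_N(n)}=k_s\langle n\rangle^2,\qquad k_s=\int_0^\infty\frac{x\,dx}{x^{2s}+(1+x^{-2})^{3/2}}.
$$
So $\mathcal H+\mathcal I$ equals $k_s\mathbb E\|u\|_{H^1}^2$ plus a constant depending on $M$. The first claim follows from conservation of (1.1). Continuity follows from Lemma 2.5, (5.1) and dominated convergence. ∎

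The next lemma shows that $\mathcal H$ controls an $H^1$ distance to Gaussian fields, for two replicas at once.

**Lemma 5.2.** *Let $N>0$, let $R:\mathcal V\to\mathcal V$ be continuous, and let $\tilde\xi$ be an independent copy of $\xi_N$. Let $u'$ be a replica of $u$ given*
$$
Y=\big(u+R(u)+\xi_N,\ R(u)+\tilde\xi\big). \tag{5.2}
$$
*Put $m=\frac12(u+u')$, $w=u-u'$, $y=u+\xi_N-\tilde\xi$ and $\varepsilon=R(u)-\mathbb E[R(u)|y]$.*

*On an enlarged probability space one can write $m=m^{\rm g}+m^{\rm e}$ and $w=w^{\rm g}+w^{\rm e}$, where $m^{\rm g}$ and $w^{\rm g}$ are independent Gaussian fields with spectra at most $\lambda$ and $2\min(\lambda,\Sigma_N)$, and*
$$
\mathbb E\big(\|m^{\rm e}\|_{H^1}^2+\|w^{\rm e}\|_{H^1}^2+N^2\|w^{\rm e}\|_2^2\big)\lesssim\mathcal H(u)+N^2\,\mathbb E\|\varepsilon\|_2^2. \tag{5.3}
$$
*Moreover, $u$ can be coupled with $z\sim\mu$ so that $\mathbb E\|u-z\|_{H^1}^2\lesssim\mathcal H(u)$.*

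We call $m^{\rm g},w^{\rm g}$ the *Gaussian parts* and $m^{\rm e},w^{\rm e}$ the *energy parts*.

*Proof.* For $j\in\mathbb Z$ put $N_j=2^jN$ and
$$
y_j=u+\mathbf 1_{j\le0}\,\varepsilon+\xi_{N_j},\qquad \tilde y=\varepsilon+\tilde\xi.
$$
The difference of the two components is $y$, both for $Y$ and for $(y_0,\tilde y)$. Hence these two pairs determine each other.

Let $\mathcal F_j$ be generated by $(y_i)_{i\le j}$, together with $\tilde y$ when $j\ge0$. Call *reference model* the case $u\sim\mu$, $R=0$. Let $\mathsf H_j$ be the relative entropy of the generators of $\mathcal F_j$ with respect to the reference model.

*Step 1: entropy bound.* We claim that
$$
\mathsf H_j\le H_{N_{j+1}}(u)+3\min(N_j,N)^{2s}\,\mathbb E\|\varepsilon\|_2^2. \tag{5.4}
$$
The $y_i$ with $i<\min(j,0)$ are obtained by adding independent noise and contribute nothing.

For $j<0$ write $y_j=(u+\xi_{N_{j+1}})+\varepsilon+(\xi_{N_j}-\xi_{N_{j+1}})$. The last term is independent of the first two and has spectrum at least $N_j^{-2s}/2$. The chain rule and convexity give (5.4).

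For $j\ge0$, the family $(y,y_1,\dots,y_{j+1})$ is obtained from $y_{j+1}$ by adding independent noise, so it has relative entropy $H_{N_{j+1}}(u)$. Given this family and $u$, the variable $\tilde y$ is Gaussian with spectrum at least $\Sigma_N/3$. Its law is the reference conditional law shifted by $\varepsilon$. Since $y_0=y+\tilde y$, (5.4) follows in the same way.

By monotonicity of $H_N$, (5.4) implies
$$
\sum_jN_j^{2-2s}\mathsf H_j\lesssim\mathcal H(u)+N^2\,\mathbb E\|\varepsilon\|_2^2. \tag{5.5}
$$

*Step 2: coupling scale by scale.* Let $a_j$ be the multiplier $\lambda/(\lambda+\Sigma_{N_j})$, and put $d_j=a_jy_j-a_{j-1}y_{j-1}$. Then $u=\sum_jd_j$ in mean square.

In the reference model $a_jy_j=\mathbb E[u|\mathcal F_j]$. There, $d_j$ is a Gaussian field independent of $\mathcal F_{j-1}$, with spectrum
$$
\Gamma_j=\lambda(a_j-a_{j-1})\le\min\big(\Sigma_{N_{j-1}},\lambda^2/\Sigma_{N_j}\big)\lesssim N_j^{-2s}\min(1,N_j/\langle n\rangle)^4. \tag{5.6}
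$$

In the actual model, apply (2.2) conditionally on $\mathcal F_{j-1}$, with a measurable choice of coupling and a new independent uniform variable for each $j$. We obtain Gaussian fields $\eta_j$ of spectrum $\Gamma_j$. Each is independent of $\mathcal F_{j-1}$ and the earlier uniform variables, hence of the earlier $\eta_i$. By the chain rule, $b_j=d_j-\eta_j$ satisfies
$$
\mathbb E\sum_n|\hat b_j(n)|^2/\Gamma_j(n)\le\mathsf H_j.
$$
By (5.6),
$$
\sum_jN_j^{2s-2}\langle n\rangle^2\Gamma_j(n)\lesssim1,\qquad \sum_{j\ge1}N_j^{2s-2}N^2\Gamma_j(n)\lesssim1.
$$
Let $b_-,z_-$ be the sums of $b_j,\eta_j$ over $j\le0$, and let $b_+,z_+$ be the sums over $j\ge1$. By Cauchy–Schwarz in $j$,
$$
\mathbb E\big(\|b_-\|_{H^1}^2+\|b_+\|_{H^1}^2+N^2\|b_+\|_2^2\big)\lesssim\sum_jN_j^{2-2s}\mathsf H_j. \tag{5.7}
$$
The field $z=z_-+z_+$ has spectrum $\lambda$. Taking $R=0$ proves the last assertion of the lemma.

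*Step 3: the replica.* Let $\mathcal F$ be generated by $\mathcal F_0$ and the uniform variables with $j\le0$. It is generated by $Y$ and variables independent of $(u,Y)$. Take a replica $(u',z_+',b_+')$ of $(u,z_+,b_+)$ given $\mathcal F$. Then $u'$ is a replica of $u$ given $Y$.

The fields $z_-,z_+,z_+'$ are independent, and $z_+$ has spectrum $\lambda\Sigma_N/(\lambda+\Sigma_N)$. Set $m^{\rm g}=z_-+\frac12(z_++z_+')$ and $w^{\rm g}=z_+-z_+'$. Then $m^{\rm e}=b_-+\frac12(b_++b_+')$ and $w^{\rm e}=b_+-b_+'$. Now (5.3) follows from (5.5) and (5.7). ∎

## 6. Poincaré–Dulac normal form reduction and remainder estimates

In this section $E$ is large and $N\ge E^{1/2}$. We write $\psi$ for the multiplier $\psi_N$.

### 6.1. The normal form

Set
$$
\tau_K=\max\big(K^{-2},\ E^{-1}K^{-3}\min(K,N)^{5/3}\big)\quad\text{if }K\le N^{5/3},\qquad \tau_K=0\quad\text{otherwise},
$$
$$
\gamma_K=N^{-\sigma}\min(1,K/N)^{3/2},\qquad \rho_K=\gamma_K\max(1,K/N)^3,\qquad \bar\rho_K=\rho_{\max(K,N)}.
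$$
Since $\tau_K\le K^{-3}\min(K,N)^{5/3}$, we have
$$
\tau_K\rho_K\le N^{-4/3-\sigma},\qquad \tau_K\gamma_K\bar\rho_K\le N^{-2-2\delta}. \tag{6.1}
$$
If $\tau_K>K^{-2}$, both bounds gain a factor $E^{-1}$. In that case $K>E^{3/2}$ and
$$
\tau_K\le E^{-1}K^{-4/3}\le E^{-3}. \tag{6.2}
$$
So Lemma 2.1(3) always applies with $\tau=\tau_K$.

Let $F_{\le K}(f)=\Pi P_{\le K}(|P_{\le K}f|^2P_{\le K}f)$ and $F_K=F_{\le K}-F_{\le K/2}$. Then $F=\sum_KF_K$ on $\mathcal V$. Put $F_K^t(f)=S(-t)F_K(S(t)f)$.

Fix a real even Schwartz function $\phi$ with $\int\phi=1$ and $\operatorname{supp}\hat\phi\subset(-\frac18,\frac18)$. The function $k(t)=\mathbf 1_{t>0}-\int_{-\infty}^t\phi$ decays rapidly. Define
$$
\bar F_K=\int\phi(t)F_K^{\tau_Kt}\,dt,\qquad \bar F=\sum_K\bar F_K,\qquad R_K=\tau_K\int k(t)F_K^{\tau_Kt}\,dt.
$$

The correction has to be switched off where $u$ is large. Let $\chi_K(\zeta)=\zeta\varphi(|\zeta|/K)$ for $\zeta\in\mathbb C$, so that $|d^j\chi_K|\lesssim K^{1-j}$. Put
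$$
U_K=\begin{cases}\chi_K(P_{\le2K}u)&\text{if }\tau_K=K^{-2},\\ P_{\le2K}u&\text{otherwise,}\end{cases}\qquad\qquad R(u)=-i\sum_KR_K(U_K).
$$
The map $R:\mathcal V\to\mathcal V$ is smooth, and its values have frequencies $\lesssim N^{5/3}$.

Let $\mathcal L=\partial_t-i\Delta$, where time derivatives are taken along (1.2). For any curve $U$ and fixed $t'$,
$$
\mathcal L\big(F_K^{t'}(U)\big)=\partial_{t'}F_K^{t'}(U)+dF_K^{t'}(U)\,\mathcal LU.
$$
Integrate against $k$ and use $k'=\delta_0-\phi$. This gives
$$
i\mathcal L(u+R)=\bar F+\mathcal E,\qquad i\mathcal LR=\bar F-F+\mathcal E, \tag{6.3}
$$
where
$$
\mathcal E(u)=\sum_{K\le N^{5/3}}\Big\{(\bar F_K-F_K)(U_K)-(\bar F_K-F_K)(P_{\le2K}u)+dR_K(U_K)\,\mathcal LU_K\Big\}.
$$

### 6.2. Bounds on the two replicas

Let $u$ be a random element of $\mathcal B_E\cap\mathcal V$ with $\mathcal H(u)\le E$. Let $u',m,w$ be as in Lemma 5.2, with the map $R$ just defined.

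The letter $\Theta$ denotes a random variable each of whose moments is bounded independently of $M$, $N$, $E$ and the law of $u$. We write $X\lessapprox X'$ if
$$
X\le\Theta\,(NK)^{C\kappa}X',
$$
where $C$ is absolute and $K$ is the largest dyadic frequency in the estimate. By summing with weights $K^{-\kappa}$, one $\Theta$ serves for all frequencies. Since $E\le N^2$, we have $\|u\|_2\lessapprox1$.

By Lemma 2.5, $w+[R]$ and $[R]$ are differences of two Gaussian fields of spectrum $\Sigma_N$. Lemma 2.3 gives
$$
\sup_t\|S(t)P_{\le K}g\|_\infty\lessapprox\rho_K,\qquad \sup_t\|S(t)P_{\le K}\psi g\|_\infty\lessapprox\gamma_K\qquad\text{for }g\in\{w,[R]\}. \tag{6.4}
$$

In each trilinear term of $[R_K(U_K)]$, put $[U_K]$ in $L^\infty$ and the other two factors in $L^4$. Use (2.1) if $\tau_K=K^{-2}$, and Lemma 2.1(3) otherwise. By (6.1),
$$
\|[R]\|_2\lessapprox\sum_K\tau_K\rho_KE^{1/2}\lessapprox E^{1/2}N^{-4/3-\sigma}. \tag{6.5}
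$$

This argument used (6.4) only for $g=w$. It therefore applies also to a replica $u''$ given $y=u+\xi_N-\tilde\xi$. Hence
$$
N^2\,\mathbb E\|\varepsilon\|_2^2=\tfrac12N^2\,\mathbb E\|R(u)-R(u'')\|_2^2\lesssim E,
$$
and the left side of (5.3) is $\lesssim E$.

Put
$$
D_L=L^2\|m^{\rm e}_L\|_2^2+\max(L,N)^2\|w^{\rm e}_L\|_2^2,\qquad D=E+\sum_L(NL)^{-2\kappa}D_L.
$$
We have $\mathbb ED_L\lesssim E$ and, crudely, $D_L\le\Theta(NL)^3$. Splitting according to whether $\Theta\le(NL)^\kappa$ gives, for every $\Theta$,
$$
\mathbb E(\Theta D)\lesssim E. \tag{6.6}
$$

The spectra of $m_L^{\rm g}$ and $w_L^{\rm g}$ are $\lesssim L^{-3-2\sigma}$ and $\lesssim\max(L,N)^{-3-2\sigma}$ respectively. The following bounds hold, and they remain true after applying any $S(t)$:
$$
\begin{aligned}
&\|m_L^{\rm g}\|_\infty\lessapprox L^{-\sigma},&&\|w_L^{\rm g}\|_\infty\lessapprox\min(L^{-\sigma},\gamma_L),\\
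&\|m_L^{\rm e}\|_2\lessapprox D^{1/2}/L,&&\|w_L^{\rm e}\|_2\lessapprox D^{1/2}/\max(L,N),\\
&\|w_L^{\rm e}\|_\infty\lessapprox\rho_L,&&\|w_L^{\rm e}\|_4\lessapprox D^{1/4}\max(L,N)N^{-5/3}.
\end{aligned} \tag{6.7}
$$
The last one interpolates between the $L^2$ and $L^\infty$ bounds on $w_L^{\rm e}$.

If $L\le K$ and $f$ is $m$, $w$ or one of their parts, Lemma 2.1(3) also gives
$$
\|f_L\|_2\lessapprox1,\qquad \|S(\tau_Kt)f_L\|_4\lessapprox\langle t\rangle^2E^{1/4}. \tag{6.8}
$$
Note that $w$ satisfies every bound stated for $m$. Powers of $\langle t\rangle$ are absorbed by $\phi$ and $k$, and we omit them from now on.

### 6.3. The remainders

We use the identity
$$
[\,|u|^2u\,]=2|m|^2w+m^2\bar w+\tfrac14|w|^2w. \tag{6.9}
$$

**Lemma 6.1.** *Let $J\lesssim N^{5/3}$. Let $Q$ be the identity, or $Q=S(\tau_Kt)P_{\le K'}$ with $K'\le K\le N^{5/3}$. Then $P_{\le J}[\,|Qu|^2Qu\,]=f_1+f_2$, with*
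$$
\|f_1\|_1\lessapprox DN^{-5/3},\qquad \|f_2\|_2\lessapprox E^{1/2}\bar\rho_J .
$$
*If $Q$ is the identity, then also $\|f_1\|_2\lessapprox E^{1/4}J^{5/4}DN^{-5/3}$.*

*Proof.* The operator $Q$ preserves (6.4), (6.7) and the $L^4$ bounds, so we omit it. By (6.9) we must treat products $abw$ with $a,b\in\{m,w\}$, up to conjugation.

Let $L_0$ be the least dyadic integer above $64\max(J,N)$. The function $P_{\le L_0}w+P_{>L_0}w^{\rm g}$ is $\lessapprox\bar\rho_J$ in $L^\infty$. Its contribution goes into $f_2$.

There remain the terms $abw_L^{\rm e}$ with $L>L_0$. The product $(P_{\le L/16}a)(P_{\le L/16}b)w_L^{\rm e}$ is killed by $P_{\le J}$. So one of the factors, say $a$, carries $P_{>L/16}$. Its Gaussian part contributes $\lessapprox L^{-\sigma}E^{1/2}$ in $L^2$. We sum this over $L$ and put it into $f_2$. Its energy part satisfies
$$
\|(P_{>L/16}a^{\rm e})\,w_L^{\rm e}\|_{4/3}\lessapprox D^{3/4}\min(N^{-5/3},L^{-1}),
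$$
and the sum over $L$ is $\lessapprox D^{3/4}N^{-5/3}$. These terms form $f_1$.

Putting the third factor in $L^4$ gives the $L^1$ bound. Putting it in $L^{q_*}$ and applying Bernstein's inequality gives the $L^2$ bound. ∎

**Lemma 6.2.** *One has*
$$
\big|\langle2[\bar F]-[F],\psi[R]\rangle\big|+\big|\langle[\mathcal E],\psi(w+2[R])\rangle\big|\lessapprox DN^{-2-\delta}.
$$

*Proof.* The map $2\bar F-F=F+2\sum_{K\le N^{5/3}}(\bar F_K-F_K)$ is a sum of $O(\log N)$ averages of maps $\Pi Q^*(|Qu|^2Qu)$. Decompose $\psi[R]$ into dyadic pieces of frequency $J$. By Lemma 6.1, (6.4) and (6.5), each piece contributes
$$
\lessapprox DN^{-5/3}N^{-\sigma}+E^{1/2}\bar\rho_J\min(1,N/J)^3E^{1/2}N^{-4/3-\sigma}\lesssim DN^{-2-\delta}.
$$
This proves the first bound.

For the second, put $g=\psi(w+2[R])$ and fix $K\le N^{5/3}$. Write $a=P_{\le2K}u$, $f=P_{\le2K}F(u)$ and $U=U_K$. Primes denote the same objects built from $u'$.

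*Case $\tau_K>K^{-2}$.* Here $U=a$ and $\mathcal LU=-if$, so only $dR_K(U)\mathcal LU$ is present. Its difference consists of trilinear terms in which either $a$ or $f$ is differenced. By Lemmas 2.1 and 6.1, the pairing with $g$ is
$$
\lessapprox\tau_K\gamma_K\Big(\rho_KE^{3/2}+E^{1/2}\big(E^{1/2}\bar\rho_K+E^{1/4}K^{5/4}DN^{-5/3}\big)\Big).
$$
This is $\lesssim DN^{-2-\delta}$, by (6.1) with its extra factor $E^{-1}$ and by (6.2).

*Case $\tau_K=K^{-2}$.* Let $\Lambda$ be the trilinear map underlying $F_K$, $\bar F_K$ or $\tau_K^{-1}R_K$. By (2.1) and (6.4),
$$
|\langle\Lambda(h_1,h_2,h_3),g\rangle|\lessapprox\gamma_K\prod_j\|h_j\|_{q_j}\qquad\text{when }\sum_j1/q_j=1. \tag{6.10}
$$
Let $\mathcal O=\{\max(|a|,|a'|)>K\}$ and
$$
b=K\mathbf 1_{\mathcal O}+K^{-1}(|\nabla a|+|\nabla a'|)+K^{-2}(|\Delta a|+|\Delta a'|).
$$
The inequalities of Chebyshev and Bernstein give $\|b\|_4\lesssim E^{1/4}$. We also have
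$$
|U|\lesssim\min(|a|,K),\quad |[U]|\lessapprox\rho_K,\quad |U-a|\le K^{-2}|a|b^2,\quad |[U-a]|\lessapprox K^{-2}\rho_Kb^2.
$$
The first two terms of $\mathcal E$ combine into trilinear expressions with one argument $U-a$. By (6.10), their contribution is $\lessapprox K^{-2}\gamma_K\rho_KE$.

For the last term of $\mathcal E$, the chain rule gives $\mathcal LU=-d\chi_K(a)(if)+Z$, with
$$
Z=d\chi_K(a)(i\Delta a)-i\,d\chi_K(a)\Delta a-i\sum_jd^2\chi_K(a)(\partial_ja,\partial_ja).
$$
Both $Z$ and $Z'$ vanish outside $\mathcal O$, and $K\le b$ on $\mathcal O$. Hence $|Z|\lesssim b^3$ and $|[Z]|\lessapprox\rho_Kb^2$. Also $\|f\|_{4/3}\lessapprox E^{3/4}$ by (2.1). It follows that
$$
\|\mathcal LU\|_{4/3}\lessapprox E^{3/4},\qquad |[\mathcal LU]|\lessapprox|[f]|+\rho_Kb^2+\rho_KK^{-1}|f'|.
$$
By Lemma 6.1 and (2.1), $[f]=f_1+f_2$ with the bounds of that lemma for $J\sim K$. We apply (6.10) with the following exponents.

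- If a factor $U$ is differenced, use $(\infty,4,\frac43)$.
- For $f_2$ and $\rho_Kb^2$, use $(4,4,2)$.
- For $\rho_KK^{-1}|f'|$, use $(\infty,4,\frac43)$ and $|U|\lesssim K$.
- For $f_1$, use $(\infty,\infty,1)$ and $|U|\lesssim K$.

The total is $\lessapprox\tau_K\gamma_K\bar\rho_KE+\gamma_KDN^{-5/3}$, which is $\lesssim DN^{-2-\delta}$ by (6.1). There are $O(\log N)$ values of $K$, so the lemma follows. ∎

## 7. Uniform bound on the variation of the information

We keep the setting of Section 6.

### 7.1. The main term

**Lemma 7.1.** *One has $\big|\mathbb E\operatorname{Im}\langle[\bar F],\psi w\rangle\big|\lesssim EN^{-2-\delta/5}$.*

*Proof.* For a symbol $p$, let $\Lambda_p(f^1,f^2,f^3,f^4)$ be the sum, over all dyadic localizations of the four functions, of the *blocks*
$$
\sum_{n_1-n_2+n_3-n_4=0}p(\vec n)\,\hat\phi(\tau_K\Omega)\,\widehat{f^1}(n_1)\overline{\widehat{f^2}(n_2)}\,\widehat{f^3}(n_3)\overline{\widehat{f^4}(n_4)}.
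$$
Here $K=K_1\ge\dots\ge K_4$ are the ordered dyadic sizes. Write $\psi_j=\psi_N(n_j)$. By (6.9) and symmetrization, $\operatorname{Im}\langle[\bar F],\psi w\rangle$ is the imaginary part of
$$
\Lambda_{\psi_4-\psi_3}(m,m,w,w)+\Lambda_{\psi_4}(m,w,m,w)+\tfrac1{16}\Lambda_{\psi_4-\psi_3+\psi_2-\psi_1}(w,w,w,w). \tag{7.1}
$$

None of the three forms contains a pairing of Gaussian parts. Indeed, $m^{\rm g}$ and $w^{\rm g}$ are independent. In the second form, equal letters carry the same conjugation. In the other two, the symbol vanishes when equal letters with opposite conjugations have the same frequency.

The symbol of the third form is a sum of two symbols of the first kind. Since $w$ obeys the bounds for $m$, all size estimates for the first form apply to the third.

Blocks with $K\le N^{1/2}$ are $\lessapprox\rho_K^2\le N^{-2-1/6}$, by putting two factors $w$ in $L^\infty$ and the other factors in $L^2$. We claim that every other block is, up to a term of mean zero,
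$$
\lessapprox DN^{-2}K^{-\delta/2}. \tag{7.2}
$$
There are $O(\log^3K)$ blocks for each $K$. So the lemma follows from (7.2) and (6.6) when $\kappa$ is small.

*Step 1: reduction to $K\ge N$.* Suppose $K<N$. At dyadic frequencies up to $K$, the field $(N/K)w$ and its parts satisfy the bounds of §6.2 with $N$ replaced by $K$. This replacement does not change $\tau_K$. It also preserves the bounds
$$
|\partial^\nu\psi_N(\xi)|\lesssim\min(1,N/L)^3L^{-|\nu|}\qquad(\langle\xi\rangle\sim L\lesssim K), \tag{7.3}
$$
which are all that we use about $\psi$. Each form has at least two factors $w$. So (7.2) for $N=K$, multiplied by $(K/N)^2$, gives (7.2).

Assume from now on that $K\ge N$. Let $L_1\ge L_2$ be the sizes of the two factors $m$, and $J_1\ge J_2$ those of the two factors $w$, consistently with the order of §2.2. The last position is $L_2$ or $J_2$.

*Step 2: the second form with $L_1\le K/16$.* Here $J_1\sim J_2\sim K$. If $K\le N^{5/3}$, the block vanishes by Lemma 2.2(1).

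Let $K>N^{5/3}$. If both factors $w$ are replaced by their Gaussian parts, the bound is $(N/K)^3K^{-2\sigma}$. Otherwise, put an energy part of $w$ in $L^2$, the other factor $w$ in $L^\infty$, and both factors $m$ in $L^4$. The bound is then $DK^{-1}N^{-\sigma}$. Both bounds imply (7.2).

*Step 3: the symbol.* In all remaining blocks $|p|\lesssim L_1/K$. More precisely, the block is bounded by an average of expressions
$$
C\,\frac{L_1}K\min(1,N/J_2)^3\int|m_{L_1}m_{L_2}w_{J_1}w_{J_2}|, \tag{7.4}
$$
in which the factors are translated and evolved by $S(\tau_Kt)$. For $L_1>K/16$ this follows directly from (7.3). For $L_1\le K/16$ the symbol is $\pm(\psi_N(\xi+\eta)-\psi_N(\xi))$, with $|\xi|\sim K$ and $\eta=\pm(n_1-n_2)$. By (7.3), it is $(L_1/K)(N/K)^3$ times a uniformly smooth function of $(\xi/K,\eta/L_1)$. Expanding this function in a Fourier series gives (7.4).

Now split the first three factors into Gaussian and energy parts, leaving the last factor whole. The bound (7.4) applies to each resulting term.

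*Step 4: at least two energy parts.* Suppose the factors $L_1$ and $J_1$ are both energy parts. Estimate the factors $L_1,J_1,L_2,J_2$ in $L^2,L^4,L^4,L^\infty$. Then (7.4) is
$$
\lessapprox DN^{-\sigma}\min(N^{-5/3},K^{-1})\le DN^{-2}K^{-\delta/2}.
$$

Otherwise exactly one of these two factors is an energy part, and so is the higher of $L_2,J_2$. By (6.7), the product of the factors $L_1$ and $J_1$, times $L_1/K$, has $L^2$ norm $\lessapprox D^{1/2}N^{-1}K^{-\sigma}$.

The product of the factors $L_2$ and $J_2$, times $\min(1,N/J_2)^3$, has $L^2$ norm $\lessapprox D^{1/2}N^{-2/3}$. If the energy part is $w^{\rm e}_{J_2}$, this follows from the $L^4$ bounds. If it is $m^{\rm e}_{L_2}$, then $L_2\ge J_2$, and the bound is $D^{1/2}L_2^{-1}\gamma_{J_2}\le D^{1/2}N^{-1}$.

Thus (7.4) is $\lessapprox DN^{-5/3}K^{-\sigma}\le DN^{-2}K^{-\delta}$.

*Step 5: exactly one energy part.* Put $\theta_L=\min(1,L/N)$. Divide each factor $w_L$ by $\theta_L$, and move $\theta_L$ into the symbol. Since $\min(L_1,J_2)\le K_3$, the new symbol is $\lesssim\theta_{L_1}\theta_{J_2}\le\theta_{K_3}$. Every factor of size $L$ now has the following properties.

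- Its Gaussian part has spectrum $\lesssim L^{-3-2\sigma}$.
- Its energy part is $\lessapprox D^{1/2}/L$ in $L^2$.
- The whole factor is $\lessapprox\min(1,D^{1/2}L^{-\sigma})$ in $L^2$.

Apply Lemma 2.4. Take for $a$ the last frequency, for $b$ the frequency of the energy part, and for $k_1,k_2$ the two Gaussian frequencies. We bound the tensor norms of the indicator of the support by Schur's test.

Lemma 2.2(2) applies with $\tau=E^{-1}K^{-3}N^{5/3}$, because either $\tau\le\tau_K$ or $\tau\le K^{-2}$. So the norm $a\to bk_1k_2$ is $\lesssim E^{1/2}K^{5/2}K_3N^{-5/6}$. In the other three partitions, fixing the indices on the side of $b$ leaves $O(K_4^3)$ choices, and fixing those on the side of $a$ leaves $O(K^3)$. These norms are therefore $\lesssim(KK_4)^{3/2}$.

The product of the two standard deviations and the norm of the energy part is $\lessapprox D^{1/2}K^{-1}(KK_3)^{-3/2-\sigma}$, whichever position the energy part occupies. The term is thus
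$$
\begin{aligned}
&\lessapprox\theta_{K_3}D^{1/2}K^{-1}(KK_3)^{-3/2-\sigma}\Big(E^{1/2}K^{5/2}K_3N^{-5/6}+(KK_4)^{3/2}D^{1/2}K_4^{-\sigma}\Big)\\
&\le D\,\theta_{K_3}\Big(K_3^{-1/2-\sigma}K^{-\sigma}N^{-5/6}+K_3^{-2\sigma}K^{-1-\sigma}\Big)\\
&\le D\big(N^{-4/3-\sigma}K^{-\sigma}+N^{-2\sigma}K^{-1-\sigma}\big).
\end{aligned}
$$
The last line uses $\theta_LL^{-\nu}\le N^{-\nu}$ for $0\le\nu\le1$. This implies (7.2).

*Step 6: three Gaussian parts.* Split the last factor as well. The term with four Gaussian parts has mean zero, since there is no pairing. For the other term, apply Lemma 2.4 with three Gaussian indices, and bound all tensor norms by the Hilbert–Schmidt norm. The term is
$$
\lessapprox(KK_3K_4)^{3/2}K^{-3-2\sigma}K_3^{-3/2-\sigma}\,D^{1/2}K_4^{-1}\le D^{1/2}K^{-1-3\sigma}.
$$
Since $1+3\sigma=2+3\delta$, this implies (7.2). ∎

### 7.2. Almost conservation of the information

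**Proposition 7.2.** *Let $u$ be a random solution of (1.2) with $u(t)\in\mathcal B_E$ and $\mathcal H(u(t))\le E$ for $t\in[0,T]$. Then, for $N\ge E^{1/2}$,*
$$
|I_N(u(T))-I_N(u(0))|\lesssim(1+T)\,E\,N^{2s-2-\delta/5}.
$$

*Proof.* For $0\le\theta\le1$, let $Y_{t,\theta}$ be the observation (5.2) of $u(t)$, with $R$ replaced by $\theta R$. Put
$$
\tilde I(t,\theta)=\mathsf h(Y_{t,\theta})-2\mathsf h(\xi_N).
$$
Then $\tilde I(t,0)=I_N(u(t))$. We apply Lemma 2.5 after multiplying the observation by $\Sigma_N^{-1/2}=N^s\psi^{1/2}$.

First differentiate in $\theta$. The bound (6.4) for $w$, and hence (6.5), holds for every $\theta$. Therefore
$$
|\partial_\theta\tilde I|=N^{2s}\big|\mathbb E\operatorname{Re}\langle[R],\psi(w+2\theta[R])\rangle\big|\lesssim EN^{2s-2-\delta}.
$$

Next take $\theta=1$ and differentiate in $t$. The operator $i\Delta$ is skew-adjoint and commutes with $\psi$, so it does not contribute. By (6.3),
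$$
N^{-2s}\partial_t\tilde I(t,1)=\mathbb E\operatorname{Im}\Big(\langle[\bar F],\psi w\rangle+\langle2[\bar F]-[F],\psi[R]\rangle+\langle[\mathcal E],\psi(w+2[R])\rangle\Big).
$$
This is $O(EN^{-2-\delta/5})$ by Lemmas 7.1 and 6.2 and by (6.6).

Integrate along the three segments from $(0,0)$ to $(0,1)$, then to $(T,1)$, then to $(T,0)$. ∎

### 7.3. Proof of Proposition 3.1

Take $c=\delta/40$ and $\ell=2+\log(1/\mu(A))\lesssim E^c$. Hölder's inequality with exponent $\ell$ and the Gaussian moment bounds give
$$
\mathbb E|\widehat{u(0)}(n)|^2\lesssim\ell\,\lambda(n),\qquad \mathbb E\|u(0)\|_4^4\lesssim\ell^2.
$$
By (5.1), and since $2s>3$,
$$
H_N(u(0))+I_N(u(0))\lesssim\ell\sum_n\log\big(1+(N/\langle n\rangle)^{2s}\big)\lesssim\ell\min(N^{2s},N^3).
$$
Data processing also gives $H_N(u(0))\le\ell$. As $4-2s<\frac13$, we obtain
$$
\mathcal H(u(0))+\int_0^{E^{1/2}}I_N(u(0))N^{1-2s}\,dN\lesssim\ell E^{2/3}.
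$$

Suppose that $\mathcal H(u(t'))\le E$ for $0\le t'\le t$, where $t\le T$. In Lemma 5.1, use $I_N(u(t))\ge0$ for $N<E^{1/2}$ and Proposition 7.2 for $N\ge E^{1/2}$. This yields
$$
\mathcal H(u(t))+\tfrac{k_s}2\,\mathbb E\|u(t)\|_4^4\lesssim\ell E^{2/3}+\ell^2+(1+T)E\int_{E^{1/2}}^\infty N^{-1-\delta/5}\,dN\lesssim E^{1-3c}.
$$
For large $E$, this strictly improves the assumption $\mathcal H\le E$, which holds at $t=0$. By continuity, the estimate holds on all of $[0,T]$.

The last assertion of Lemma 5.2 now provides $z\sim\mu$ with $\mathbb E\|u(T)-z\|_{H^1}^2\lesssim E^{1-3c}$. This proves Proposition 3.1, and with it Theorems 1.1 and 1.2. ∎

## References

[1] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I*, Geom. Funct. Anal. 3 (1993).

[2] J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).

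[3] J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).

[4] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[5] N. Burq, N. Tzvetkov, *Probabilistic well-posedness for the cubic wave equation*, J. Eur. Math. Soc. 16 (2014).

[6] M. Christ, J. Colliander, T. Tao, *Ill-posedness for nonlinear Schrödinger and wave equations*, arXiv:math/0311048.

[7] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Almost conservation laws and global rough solutions to a nonlinear Schrödinger equation*, Math. Res. Lett. 9 (2002).

[8] J. Colliander, T. Oh, *Almost sure well-posedness of the cubic nonlinear Schrödinger equation below $L^2(\mathbb T)$*, Duke Math. J. 161 (2012).

[9] Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).

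[10] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).

[11] J. Forlano, L. Tolomeo, *Quasi-invariance of Gaussian measures of negative regularity for fractional nonlinear Schrödinger equations*, arXiv:2205.11453.

[12] D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).

[13] C. Kaneshiro, *A new proof of the abstract random tensor estimate by Deng, Nahmod, and Yue*, arXiv:2512.02250.

[14] A. Knezevitch, *Quantitative quasi-invariance of Gaussian measures below the energy level for the 1D generalized nonlinear Schrödinger equation and application to global well-posedness*, arXiv:2506.12582.

[15] J. Lehec, *Representation formula for the entropy and functional inequalities*, Ann. Inst. Henri Poincaré Probab. Stat. 49 (2013).

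[16] J. Shen, A. Soffer, Y. Wu, *Almost sure well-posedness and scattering of the 3D cubic nonlinear Schrödinger equation*, arXiv:2110.11648.

[17] Y. Song, R. Zhang, *Global well-posedness for the defocusing cubic nonlinear Schrödinger equation on $\mathbb T^3$*, arXiv:2411.10056.

[18] Q. Su, Z. Zhao, *Global well-posedness and scattering for the three-dimensional defocusing cubic Schrödinger equation in $H^s$, $s>\frac12$*, arXiv:2609.24830.

[19] M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).

[20] N. Tzvetkov, *Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations*, Forum Math. Sigma 3 (2015).

[21] H. Yue, *Almost sure well-posedness for the cubic nonlinear Schrödinger equation in the super-critical regime on $\mathbb T^d$, $d\ge3$*, arXiv:1808.00657.
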